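\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tabularx}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bW}{\mathbf W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\sM}{\mathsf M}
\newcommand{\ii}{\mathrm i}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\gr}{gr}
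\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}

\begin{document}

\title[Boundedness of monotone Hamiltonian spaces]{Boundedness of monotone Hamiltonian spaces via Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that positive monotone symplectic manifolds of given dimension and Euler characteristic which carry a Hamiltonian circle action with isolated fixed points fall into finitely many complex cobordism classes.
This symplectic counterpart of Koll\'ar--Miyaoka--Mori boundedness was proved for $\mathrm{GKM}_3$ actions by Konstantis, Sabatini and Zoller.
We need no hypothesis on the weights.

The result comes from a hidden torus: the weights of all such actions lie in finitely many linear families, each of which satisfies the localisation identities of a torus action.
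The proof constructs Seidel elements and an equivariant cohomology ring for this torus without making it act.
We also obtain a finiteness statement for moment polytopes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov--Witten invariants can make up for the absence of algebraic geometry on a symplectic manifold.
Holmes \cite{Hol} used them in this way to carry results on the pseudoindex of Fano manifolds over to Hamiltonian GKM spaces.
Here we use them to carry over boundedness, and we drop the GKM condition.

By Koll\'ar, Miyaoka and Mori \cite{KMM}, Fano manifolds of a given dimension form a bounded family, so their Chern numbers take finitely many values.
This fails for positive monotone symplectic manifolds in general \cite[\S5]{FP}.
Konstantis, Sabatini and Zoller asked whether it holds in the presence of a Hamiltonian torus action with isolated fixed points, and whether the moment polytopes are bounded \cite[Questions (A), (B)]{KSZ}.
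They answered both questions for $\mathrm{GKM}_3$ actions of given Euler characteristic, where any three weights at a fixed point are linearly independent.
For earlier results in low dimension or low complexity, see \cite{CK} and the references in \cite[\S1.1]{KSZ}.

\textbf{Spaces.}
A \emph{monotone space of type $(n,\chi)$} is a closed connected symplectic manifold $(X,\omega)$ of dimension $2n>0$ with $[\omega]=c_1(TX)$, together with an effective Hamiltonian torus action that has exactly $\chi$ fixed points.
Thus $\chi$ is the Euler characteristic.
If the torus is $S^1$, we speak of a \emph{circle space}.

\textbf{Tools.}
The Chern numbers are rational functions of the isotropy weights \cite{AB}.
The weights themselves are unbounded, already on $\CC\PP^n$, and they can lie on very different scales, such as $1,m,m^2$.
Topology does not control this.
For example, the toric threefolds $\PP(\cO\oplus\cO(m))\to\CC\PP^2$ all have six fixed points, and $c_1^3=54+2m^2$.
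As there is no GKM graph, we record only the weights (Definition~\ref{def:ws}).

\textbf{Methods.}
The linear relations that persist along a sequence of circle spaces define a torus.
If this torus acted, each of its cocharacters would give a unit of quantum cohomology \cite{Sei}.
We construct these units from the times at which the flow nearly closes up at all fixed points.
We then use them to extend equivariant cohomology, with its Chern classes, from the circle to the torus.

\textbf{Symplectic vs.\ algebraic.}
For Fano manifolds, Theorem~\ref{thm:introA} is contained in \cite{KMM}.
Our proof uses no integrable complex structure.

\subsection{Main results}

First, we prove finiteness up to cobordism.

\begin{theorem}[Corollary~\ref{cor:cob}]\label{thm:introA}
For each $n$ and $\chi$, the monotone spaces of type $(n,\chi)$ fall into finitely many complex cobordism classes.
Equivalently, all their Chern numbers are bounded in terms of $n$ and $\chi$.
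\end{theorem}

Second, we describe the weights.

\begin{definition}\label{def:ws}
A \emph{weight system} $\bW$ of type $(n,\chi)$ consists of a lattice $\Lambda$, a set $P$ with $\chi$ elements, and for each $p\in P$ a multiset $W_p$ of $n$ non-zero elements of $\Lambda^\vee$, such that the $W_p$ together generate $\Lambda^\vee$.
We write
\[
\ft:=\Lambda\otimes\RR,\qquad \sigma_p:=\sum_{w\in W_p}w,\qquad e_p:=\prod_{w\in W_p}w .
\]
\begin{enumerate}
\item $\bW$ is \emph{admissible} if each $W_p$ spans $\ft^\vee$ and $\sum_p f(W_p)/e_p$ is a polynomial on $\ft$ for every symmetric polynomial $f$.
\item A monotone space is a \emph{projection} of $\bW$ if its fixed points can be labelled by $P$ so that some homomorphism from $\Lambda^\vee$ to its weight lattice sends each $W_p$ to the isotropy weights at $p$.
\end{enumerate}
\end{definition}

\begin{theorem}[Theorem~\ref{thm:families}]\label{thm:introB}
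For each $n$ and $\chi$, there are finitely many admissible weight systems such that every monotone space of type $(n,\chi)$ is a projection of one of them.
\end{theorem}

These systems play the role that maximal extensions of GKM graphs play in \cite{KSZ}.

\subsection{Corollaries and polytopes}

Restricting to a subtorus can make a moment polytope arbitrarily large.
By the next result, projection is the only source of large polytopes.

\begin{corollary}[\S\ref{sec:polytopes}]\label{cor:intro}
Fix $n$ and $\chi$, and let $X$ range over the monotone spaces of type $(n,\chi)$.
\begin{enumerate}
\item Up to translation, the moment polytope of $X$ is the image under a lattice homomorphism of one of finitely many lattice polytopes of dimension at most $n$.
\item Every isotropy weight of $X$ is a linear combination of the weights at any one fixed point, with coefficients in a finite subset of $\QQ$ that does not depend on $X$.
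\end{enumerate}
\end{corollary}

If $b_2(X)=1$, monotonicity is automatic after rescaling $\omega$ \cite[Lemma~5.2]{GHS}, so all our results apply.

We do not bound $\chi$ in terms of $n$.
Thus, as in \cite{KSZ}, Question (A) is answered for each fixed Euler characteristic.
Our bounds come from a compactness argument and are not explicit.

\subsection{Overview of technical results}

Table~\ref{tab} lists the steps.
Here $M$ is the fundamental solution of the equivariant quantum connection, and $\bW$ is the weight system of a sequence of circle spaces.

\begin{table}[h]
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabularx}{\textwidth}{|l|l|X|}
\hline
\textbf{Result}&\textbf{Object}&\textbf{Conclusion}\\
\hline\hline
Proposition~\ref{prop:poles}&Poles of $M$&Determined by the isotropy submanifolds\\
\hline
Theorem~\ref{thm:units}&Cocharacters $v\in\Lambda$&Give units of quantum cohomology\\
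\hline
Proposition~\ref{prop:rational}&Coefficients of $M$&Extend to rational functions on $\ft$\\
\hline
Theorem~\ref{thm:charge}&Central charge&Has no poles on $\ft$\\
\hline
Theorem~\ref{thm:ring}&$H^*_{S^1}(X)$&Extends over $\ft$ as a ring with Chern classes\\
\hline
\end{tabularx}
\vspace{1mm}
\caption{Overview of technical results.}\label{tab}
\end{table}

Several ingredients have models elsewhere.
The recursion in \S\ref{sec:poles} goes back to Givental; see \cite{FL} for non-isolated orbits.
The filtrations of \S\ref{sec:filt} are algebraic versions of action filtrations in Floer theory, cf.\ \cite{RZ}, and Proposition~\ref{prop:split} is modelled on the splitting criterion of \cite{EF}.
Near-periods were exploited for pseudo-rotations in \cite{GG}.
The central charge is that of the Gamma class \cite{Iri09}, studied for GKM manifolds in \cite{Mil}.
The Liouville step in \S\ref{sec:charge} is the classical rigidity argument of \cite{AH}.

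\subsection{Structure of the paper}

Section~\ref{sec:ws} attaches a weight system to a sequence, and \S\ref{sec:GW} collects the input from Gromov--Witten theory.
The units are constructed in \S\ref{sec:filt}.
We extend $M$ to $\ft$ in \S\ref{sec:interp} and study its central charge in \S\ref{sec:charge}.
The main results follow in \S\ref{sec:main}.

\subsection{AI disclosure}
This paper was written by an AI system and has not been refereed.

\section{Weight systems}\label{sec:ws}

\subsection{The weight system of a sequence}\label{sec:seq}

Fix a sequence $X_1,X_2,\dots$ of circle spaces of type $(n,\chi)$.
Label their fixed points by a set $P$ and order the weights at each fixed point, so that $X_i$ defines a homomorphism $\ZZ^{n\chi}\to\ZZ$.
Pass to a subsequence along which each element of $\ZZ^{n\chi}$ maps to zero either for all large $i$ or for no large $i$.
Let $\Lambda^\vee$ be the quotient by the elements of the first kind.
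It is torsion-free, and the images of the standard basis form a weight system $\bW$.

For large $i$, the space $X_i$ is the projection of $\bW$ along a vector $\xi_i\in\Lambda$, which is primitive by effectiveness.
By construction,
\begin{equation}\label{eq:generic}
\text{for each non-zero }\beta\in\Lambda^\vee,\qquad \beta(\xi_i)\neq0\ \text{ for all large }i.
\end{equation}
After passing to a further subsequence, $|\beta(\xi_i)/\alpha(\xi_i)|$ converges in $[0,\infty]$ for all $\beta$ and all $\alpha\ne0$.
We write $\beta\preceq\alpha$ if the limit is finite.
This is a total preorder on the non-zero elements.
Let $\ft_\alpha$ be the common kernel of all $\beta\preceq\alpha$.

Let $\cB\subset\Lambda^\vee$ consist of all weights and all non-zero differences $\sigma_p-\sigma_{p'}$.
A \emph{wall} is a hyperplane $\{\beta=k\}\subset\ft$ with $\beta\in\cB$ and $k\in\ZZ$.
It has \emph{direction} $\beta$, and it is \emph{linear} if $k=0$.
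Points on no wall are \emph{generic}, and the components of the generic locus are \emph{chambers}.

\begin{lemma}\label{lem:dense}\leavevmode
\begin{enumerate}
\item If $\eta\in\ft$ lies on no linear wall, then some $p$ has $w(\eta)<0$ for all $w\in W_p$.
\item If $U\subset\ft$ is open and non-empty, then $\ft=\Lambda+\RR\xi_i+U$ for large $i$.
\item If $U$ is a non-empty open subset of a wall $\{\alpha=\kappa\}$, then $U$ meets $\RR\xi_i+2\Lambda+\ft_\alpha$ for large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The equivariant Todd genus of $X_i$ is $1$, so $\sum_p\prod_{w\in W_p}(1-e^{w})^{-1}=1$ on $\RR\xi_i$.
After clearing denominators, this identity involves finitely many exponents.
By \eqref{eq:generic} it therefore holds on $\ft$.
Evaluate it at $s\eta$ and let $s\to+\infty$.

A sequence of closed subgroups of a compact torus becomes dense if each non-trivial character is eventually non-trivial on them.
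With \eqref{eq:generic}, this gives (2).

For (3), take $\alpha$ primitive.
Consider the image of $\alpha^\perp\cap(\RR\xi_i+2\Lambda)$ in the torus $\alpha^\perp/(\ft_\alpha+(2\Lambda\cap\alpha^\perp))$.
The non-trivial characters of this torus are the $e^{\pi\ii\beta}$ with $\beta\preceq\alpha$ and $\beta\notin\ZZ\alpha$.
Such a character takes the value $\exp(2\pi\ii\,\beta(\xi_i)/\alpha(\xi_i))$ on the subgroup.
The ratio is bounded.
If it were an integer infinitely often, \eqref{eq:generic} would force $\beta\in\ZZ\alpha$.
\end{proof}

From now on we write $X,\xi$ for $X_i,\xi_i$, and $\bar\beta:=\beta(\xi)$.
\emph{All statements about $X$ are made for sufficiently large $i$.}
In particular $\bar\beta\ne0$ for $\beta\in\cB$.

\subsection{Equivariant cohomology}

We use complex coefficients and halve all degrees.
Vectors indexed by $P$ are multiplied entrywise.
By \cite{Kir}, $H:=H^*_{S^1}(X)$ is a free $\CC[\lambda]$-submodule of rank $\chi$ in $\CC[\lambda]^P$.
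Fix a homogeneous basis $\phi_0=1,\phi_1,\dots$ of degrees $d_a$.
Then $d_a>0$ for $a\ne0$, and $2\sum_a d_a=n\chi$.

For $\theta\in\QQ$, let $X^\theta$ be the fixed set of $e^{2\pi\ii\theta}$.
Let $H^\theta\subset\CC[\varepsilon]^P$ be its equivariant cohomology, with the parameter now called $\varepsilon$.
The multiset of the numbers $\lceil\theta\bar w\rceil-\theta\bar w$, $w\in W_p$, depends only on the component of $X^\theta$ containing $p$.

Let $\eta\in\ft$.
The \emph{initial part} of a non-zero vector $(f_p)$ keeps the entries at those $p$ in its support where $\sigma_p(\eta)$ is smallest.
For a module $L$ of vectors, $\ini_\eta L$ is the span of the initial parts of its elements.
We will need the condition
\begin{equation}\label{eq:D}
\ini_\eta H^\theta=\bigoplus_p\varepsilon^{m_p}\CC[\varepsilon],\qquad
m_p=\#\{w\in W_p:\theta\bar w\in\ZZ,\ w(\eta)>0\}.
\end{equation}
By monotonicity, the moment map can be normalised to take the value $-\bar\sigma_p$ at $p$.
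Equivariant Morse theory on $X^\theta$ therefore gives \eqref{eq:D} for $\eta=\pm\xi$.

\section{Equivariant Gromov--Witten theory}\label{sec:GW}

\subsection{The fundamental solution}

Let $X'$ be any closed symplectic manifold with a Hamiltonian action of a torus $T$.
Let $\tau=\sum\tau_a\phi_a$ for a homogeneous basis $\phi_a$ of $H_T^*(X')$.
Let $\star$ be the big equivariant quantum product, with curves of class $A$ weighted by $q^{\omega(A)}$, and put $\nabla_a:=z\partial_a+\phi_a\star$, where $\partial_a=\partial/\partial\tau_a$.
For an isolated fixed point $p$ with Thom class $\Th_p$, define
\begin{equation}\label{eq:M}
M_p(f):=f|_p+\sum_{(A,m)\ne(0,0)}\frac{q^{\omega(A)}}{m!}
\Big\langle f,\tau,\dots,\tau,\frac{\Th_p}{z-\psi}\Big\rangle_{0,m+2,A},
\end{equation}
extended linearly in $z,q,\tau$.
For $m\in\ZZ$ we write
\[
[y]_m:=z^m\,\frac{\Gamma(1+y/z)}{\Gamma(1+y/z-m)}.
\]
This is a rational function, equal to $y(y-z)\cdots(y-(m-1)z)$ if $m\ge0$.

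We use the following standard properties as a black box.
In the symplectic category, the invariants and virtual localisation are established in \cite{Hir}.
See \cite[\S3.3]{Cai} for (GW1) and (GW2).
Property (GW4) is \cite[Theorem~3.14]{Iri17}; its symplectic version is the subject of \cite[\S3.4]{Cai}.
\begin{itemize}
\item[(GW1)] $M_p\circ\nabla_a=z\partial_a\circ M_p$.
For our space $X$, the operator $\nabla_q:=zq\partial_q+c_1^{S^1}\star$ also satisfies $M_p\circ\nabla_q=(zq\partial_q+\bar\sigma_p\lambda)\circ M_p$.

\item[(GW2)] At $\tau=0$, the vectors $M(z^kf)$, $k\ge0$, have the same $q$-adically completed span as the vectors with entries
\[
(-z)^kf|_p+\sum_{A\ne0}q^{\omega(A)}\Big\langle f\psi^k,\frac{\Th_p}{z-\psi}\Big\rangle_{0,2,A}.
\]

\item[(GW3)] Each invariant is a sum over fixed components of the moduli space.
The contribution of a component depends only on a neighbourhood in $X'$ of its curves, and it factors at every node whose smoothing has non-zero weight.
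The coefficients of $M_p(f)$ are rational functions.
Their denominators are products of $z$ and of forms $w+kz$, with $w$ a weight at $p$ and $k\ge1$.

\item[(GW4)] Let $\kappa$ be a cocharacter of $T$ with Hamiltonian $h_\kappa$, and let $x$ denote the equivariant parameters.
At $\tau=0$ there is a bijection $\mathbb S_\kappa$ of $H_T^*(X')[z]$, taken with coefficients in the Novikov field, such that
\[
M_p(\mathbb S_\kappa f)(x,z)=q^{h_\kappa(p)}\prod_{w}[w(x)]_{w(\kappa)}\cdot M_p(f)(x-z\kappa,z),
\]
where $w$ runs over the weights at $p$.
\end{itemize}

For $X$, everything is homogeneous with $\deg\lambda=\deg z=\deg q=1$ and $\deg\tau_a=1-d_a$.
Each $\tau$-coefficient of $\star$ is polynomial in $q$, and $M(f)\equiv f$ modulo $(q,\tau)$.
Over $\CC[\lambda^{\pm1}][[q,\tau]]$, the restrictions to the fixed points deform to characters $\ev_p$ of $(H,\star)$.
Givental's asymptotic form of the solution \cite{Giv} is a formal consequence of this and (GW1).
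\begin{itemize}
\item[(GW5)] $M_p=e^{\mathsf u_p/z}\mu_p$, where $\mathsf u_p\in\CC[\lambda^{\pm1}][[q,\tau]]$ vanishes at $q=\tau=0$ and $\partial_a\mathsf u_p=\ev_p(\phi_a)$.
The coefficients of $\mu_p(f)$ are regular at $z=0$, and $\mu_p(f)\equiv\mu_p(1)\ev_p(f)$ modulo $z$.
\end{itemize}

\subsection{Analysis of the poles}\label{sec:poles}

Let $S:=\CC[\lambda,z]$.
For $\theta\in\CC$ put $\varepsilon:=\lambda-\theta z$, and let $\cO_\theta$ be obtained from $S$ by inverting the homogeneous elements prime to $\varepsilon$.
We call this the localisation \emph{along the line $\theta$}, and localise along $z=0$ in the same way.
A module of vectors is \emph{standard} along a line if its localisation consists of all regular vectors.
For $\eta\in\ft$, define
\[
\gamma_p(\eta):=\prod_{w\in W_p}[\bar w\lambda]_{\lceil w(\eta)\rceil},\qquad
k_p(\eta):=\sum_{w\in W_p}\lceil w(\eta)\rceil,\qquad
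\age_p(\eta):=k_p(\eta)-\sigma_p(\eta).
\]

\begin{proposition}\label{prop:poles}
Let $\tau=0$.
For $\theta\in\QQ$, the $\cO_\theta((q))$-span of $M(H)$ equals that of $q^{-k(\theta\xi)}\gamma(\theta\xi)H^\theta$.
For $\theta\notin\QQ$, it is $\cO_\theta((q))^P$.
\end{proposition}

\begin{proof}
\textit{Claim 1: Let $Y\subset X'$ be a closed invariant symplectic submanifold whose fixed points are isolated in $X'$, with $H_T^*(X')\to H_T^*(Y)$ onto.
Near any value of $(x,z)$ where no denominator of \textup{(GW3)} vanishes for $p\in Y^T$, the vectors $(M_p(f))_{p\in Y^T}$ have the same span as $H_T^*(Y)$.}

\textit{Proof of Claim 1:}
The Poincar\'e pairing on $Y$ of this vector with $b\in H_T^*(Y)$ is obtained from \eqref{eq:M} by replacing $\Th_p$ with the push-forward of $b$.
Its expansion in $1/z$ has polynomial coefficients, so its only denominators are those of (GW3).
By Poincar\'e duality, the vector lies in the span of $H_T^*(Y)$.
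Modulo $q$ it is $f|_Y$, which proves Claim 1.

Taking $Y=X$ settles the cases $\theta=0$ and $\theta\notin\QQ$.
Let $\theta\in\QQ\setminus\{0\}$, and let $Y$ be a component of $X^\theta$.
By homogeneity we may set $\lambda=1$ and expand at $z=1/\theta$.

\textit{Claim 2: The span of $M(H)$ is the direct sum of its projections to the sets $P\cap Y$.
The projection to $P\cap Y$ does not change if $X$ is replaced by a closed Hamiltonian circle manifold that agrees with $X$ near $Y$.}

\textit{Proof of Claim 2:}
Let $(g_p)$ be one of the vectors displayed in (GW2), and let $p\in Y$.
The principal part $g_p^-$ at $z=1/\theta$ comes from the fixed stable maps for which $\psi$ has weight $1/\theta$ at the second marking.
The other terms give the regular part $g_p^+$.

In such a map, follow the components from the second marking for as long as they meet in nodes with opposite tangent weights.
The element $e^{2\pi\ii\theta}$ rotates each of them by a full turn, so this chain lies in $Y$.
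It ends at some $p'\in P\cap Y$.
There we find either the first marking, or a node at which the rest of the curve has cotangent weight different from $1/\theta$.
By (GW3),
\begin{equation}\label{eq:rec}
g_p^-(z)=\sum_{p'\in P\cap Y}\int_{[\mathcal C(p,p')]^{\mathrm{vir}}}
\frac{q^{\omega}\,e_p(\xi)}{(z-\psi)\,e(N^{\mathrm{vir}})}\;g_{p'}^+(-\psi').
\end{equation}
Here $\mathcal C(p,p')$ is the moduli space of the chains, which have area $|\theta(\bar\sigma_p-\bar\sigma_{p'})|$.
The class $\psi'$ is the cotangent class at $p'$, so $-\psi'$ is $1/\theta$ plus a nilpotent class.

The equations \eqref{eq:rec} involve only a neighbourhood of $Y$, and a solution is determined by its regular part.
Modulo $q$, the regular parts of our vectors span all polynomial vectors.
So the span of $M(H)$ over $\CC[[z-1/\theta]]$ and power series in $q$ is the space of all solutions.
This proves Claim 2.

\textit{Conclusion:}
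Let $N$ be the normal bundle of $Y$, and let $X':=\PP(N\oplus\CC)$ with a symplectic form that agrees with $\omega$ near $Y$.
Define a second circle action $\kappa$ on $X'$ as follows.
Run the given action at speed $\theta$, and rotate the eigenbundle of $e^{2\pi\ii\theta}$ with eigenvalue $e^{-2\pi\ii\varphi}$, $0<\varphi<1$, at speed $\varphi$.
This flow has period one, and its weights at $p\in P\cap Y$ are $\lceil\theta\bar w\rceil$.
Its Hamiltonian on $P\cap Y$ is $-k_p(\theta\xi)$ up to a constant.

Apply (GW4) to the resulting two-torus, and restrict the parameter $x$ to the first circle.
The prefactor is $q^{-k_p(\theta\xi)}\gamma_p(\theta\xi)$.
At $x-z\kappa$ the weights are
\[
\bar w\varepsilon-(\lceil\theta\bar w\rceil-\theta\bar w)z .
\]
Thus no denominator of (GW3) vanishes at $\varepsilon=0$, and the torus acts on $Y$ with parameter $\varepsilon$.
Claim 1 gives the asserted span for $X'$, and Claim 2 transfers it to $X$.
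\end{proof}

\section{Filtrations and hidden Seidel elements}\label{sec:filt}

\subsection{Leading vectors}

In this section $\tau=0$.
For $\eta\in\ft$ and a non-zero homogeneous $f\in H[z,q^{\pm1}]$, let
\[
\val_\eta(f):=\min_p\big(\ord_qM_p(f)+\sigma_p(\eta)\big).
\]
The \emph{leading vector} of $f$ has as its $p$-th entry the coefficient of $q^{\val_\eta(f)-\sigma_p(\eta)}$ in $M_p(f)$.
Let $\gr_\eta$ be the $S$-module spanned by all leading vectors.
We grade it by giving an entry of degree $d$ at $p$ the degree $d-\sigma_p(\eta)$.
For the quantum ring $R:=(H[q^{\pm1}],\star)$ we define $\val_\eta$ and $\gr_\eta R$ in the same way, with $\ev_p$ in place of $M_p$.

The following facts are immediate, for $\gr_\eta$ and for $\gr_\eta R$ alike.
\begin{itemize}
\item[(F1)] $\gr_0=H[z]$ and $\gr_0R=H$.
\item[(F2)] $\gr_{\eta+s\eta'}=\ini_{\eta'}\gr_\eta$ for small $s>0$.
\item[(F3)] $\dim(\gr_\eta)_{\le N}$ is the dimension of the space of degree-zero elements with $\val_\eta\ge-N$.
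It is finite, and it is locally constant in $\eta$ as long as no $N+\sigma_p(\eta)$ is an integer.
\end{itemize}

\begin{lemma}\label{lem:local}
The module $\gr_\eta$ is standard along $z=0$ and along the lines $\theta\notin\QQ$.
Along $\theta\in\QQ$ it agrees with $\gamma(\theta\xi)\ini_{\eta-\theta\xi}H^\theta$.
If \eqref{eq:D} holds for $\theta$ and $\eta-\theta\xi$, then it agrees there with $\gamma(\eta)S^P$.
\end{lemma}

\begin{proof}
By truncating in $q$ and clearing denominators, we see that the localisation of $\gr_\eta$ is spanned by the leading vectors of the $\cO_\theta((q))$-span of $M(H)$.
We have
\[
\sigma_p(\eta)-k_p(\theta\xi)=\sigma_p(\eta-\theta\xi)-\age_p(\theta\xi),
\]
and the last term is constant on each component of $X^\theta$.
So Proposition~\ref{prop:poles} gives the localisations along the lines $\theta$, and (GW5) gives the one along $z=0$.
Finally, the order of $\gamma_p(\eta)/\gamma_p(\theta\xi)$ along $\theta$ is the number of $w\in W_p$ with $\theta\bar w\in\ZZ$ and $w(\eta)>\theta\bar w$.
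\end{proof}

\begin{proposition}\label{prop:split}
Let $V=\RR\xi$ or $V=\ft$. Assume that
\begin{itemize}
\item[(i)] \eqref{eq:D} holds for $\theta$ and $\eta-\theta\xi$ whenever $\theta\in\QQ$ and $\eta\in V$ is generic;
\item[(ii)] the multiset $\{\age_p(\eta)\}_{p\in P}$ extends continuously from generic $\eta\in V$ to all of $V$.
\end{itemize}
Then for all $\eta\in V$, the module $\gr_\eta$ is free and $\gr_\eta R=\gr_\eta|_{z=0}$.
For generic $\eta\in V$ we have $\gr_\eta=\gamma(\eta)S^P$.
\end{proposition}

\begin{proof}
Let $\eta$ be generic.
By Lemma~\ref{lem:local}, the modules $\gr_\eta$ and $\gamma(\eta)S^P$ agree along every line.
So the first has finite codimension $\delta(\eta)$ in the second.
Both are constant on chambers, and for large $N$,
\[
\dim(\gr_\eta)_{\le N}=\sum_p\dim S_{\le N-\age_p(\eta)}-\delta(\eta).
\]
By (F3) and (ii), $\delta$ takes the same value on adjacent chambers.
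As $\eta\to0$ along $\RR\xi$, the ages tend to the degrees $d_a$.
Hence (F1) gives $\delta=0$.

By (F2), every $\gr_\eta$ has a free initial module, so it is free.
Choose elements whose leading vectors form a basis.
By the finiteness in (F3), they form a basis of $H[z,q^{\pm1}]$ over $S[q^{\pm1}]$.
Their leading vectors stay independent at $z=0$, where $\gr_\eta$ is standard.
By (GW5), they therefore give a basis of $\gr_\eta R$.
\end{proof}

For $V=\RR\xi$, hypothesis (i) is Morse theory, and (ii) is Poincar\'e duality on the components of each $X^\theta$.
A free module is determined by its localisations along lines.
Hence, for $\theta\in\QQ$,
\begin{equation}\label{eq:sector}
\gr_{\theta\xi}=\gamma(\theta\xi)H^\theta[z],\qquad
\gr_{\theta\xi}R=\gamma(\theta\xi)|_{z=0}\,H^\theta .
\end{equation}

\subsection{Hidden Seidel elements}

\begin{theorem}\label{thm:units}
There is a homomorphism $v\mapsto y_v$ from $\Lambda$ to the degree-zero units of $R$ such that
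\[
\ev_p(y_v)=\rho_p(v)\prod_{w\in W_p}(\bar w\lambda/q)^{w(v)}\,(1+O(q)),
\]
where $\rho_p\colon\Lambda\to\RR^\times$ is a character with $\rho_p(\xi)=1$.
\end{theorem}

\begin{proof}
The degree-zero part of $R$ is the ring of functions on an affine curve $C$, finite and flat over the line with coordinate $\lambda/q$.
This curve is reduced.
Its places at infinity are the $\ev_p$, with local parameter $q/\lambda$.
The functions with $\val_0\ge0$ are the constants, so there are no non-trivial idempotents and $C$ is connected.

By \eqref{eq:sector}, there are functions $y_{\pm\xi}$ with leading vectors $\gamma(\pm\xi)|_{z=0}$.
Their product has $\val_0=0$ and leading vector $1$, so it equals $1$.
Let $P'\subset P$ be the set of places of an irreducible component of $C$.
The divisor of $y_\xi$ has degree zero on that component, so $\sum_{p\in P'}\bar\sigma_p=0$.
There are finitely many subsets of $P$, so \eqref{eq:generic} gives
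\begin{equation}\label{eq:degree}
\sum_{p\in P'}\sigma_p=0\quad\text{in }\Lambda^\vee.
\end{equation}

\textit{Claim 1: Let $v\in\Lambda$. A non-zero function $y$ with $\val_v(y)\ge0$ is a unit, and $\ord_q\ev_p(y)=-\sigma_p(v)$ for all $p$.}

\textit{Proof of Claim 1:}
Consider a component on which $y$ does not vanish identically.
By \eqref{eq:degree}, $y$ has no zeros there and has exactly the stated orders.
So the locus $y\ne0$ is open and closed in $C$, which proves Claim 1.

Let $U:=\{\eta\in\ft:|w(\eta)|<1/(2n)\text{ for all weights }w\}$.

\textit{Claim 2: If $v+U$ meets $\RR\xi$, then such a function $y$ exists.}

\textit{Proof of Claim 2:}
Pick a generic point $v+\eta\in\RR\xi$ with $\eta\in U$.
By Lemma~\ref{lem:dense}(1), some $p$ has $\age_p(v+\eta)=-\sigma_p(\eta)<1/2$.
By Proposition~\ref{prop:split}, there is a non-zero function $y$ with $\val_{v+\eta}(y)>-1/2$.
Then $\val_v(y)$ is an integer greater than $-1$, which proves Claim 2.

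\textit{Conclusion:}
Let $\Lambda'\subset\Lambda$ be generated by the vectors in Claim 2.
By Lemma~\ref{lem:dense}(2), the open sets $v+\Lambda'+\RR\xi+\frac12U$ with $v\in\Lambda$ cover $\ft$.
Those belonging to different cosets of $\Lambda'$ are disjoint.
As $\ft$ is connected, $\Lambda'=\Lambda$.
So units with the required orders exist for all $v$, and they can be chosen real.
Choose them on a basis of $\Lambda$ containing $\xi$, and extend multiplicatively.
\end{proof}

\begin{corollary}\label{cor:all}
The conclusions of Proposition~\ref{prop:split} hold for all $\eta\in\ft$.
Moreover, \eqref{eq:D} holds whenever $\theta\xi+s\eta$ is generic for small $s>0$.
\end{corollary}

\begin{proof}
Multiplication by $y_v$ gives
\begin{equation}\label{eq:period}
\gr_{\eta+v}R=\rho(v)\,\gamma(v)|_{z=0}\,\gr_\eta R .
\end{equation}
By Lemma~\ref{lem:dense}(2), every chamber has a translate by $\Lambda$ that meets $\RR\xi$.
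Thus $\gr_\eta R=\bigoplus_p\lambda^{k_p(\eta)}\CC[\lambda]$ for all generic $\eta$.
Now (F3) for $R$ gives hypothesis (ii).
The statement on \eqref{eq:D} follows from (F2) and \eqref{eq:sector}, and it contains hypothesis (i).
\end{proof}

\subsection{The module along a wall}

\begin{lemma}\label{lem:wall}
Let $u\in\Lambda$ lie on exactly one linear wall.
Along $\lambda=0$, the module $\rho(u)^{-1}\gamma(u)^{-1}\gr_u$ agrees with
\[
\Bigg(\prod_{w\in W_p,\ w(u)>0}\frac{w(\lambda\xi-zu)}{\bar w\lambda}\Bigg)_{p}\cdot\ini_uH .
\]
\end{lemma}

\begin{proof}
Let $\eta:=(1+s)u$ with $s>0$ small.
Put
\[
U_p:=\gamma_p(u)\prod_{w(u)>0}\frac{w(\lambda\xi-zu)}{\lambda}.
\]
This is a unit along $\lambda=0$, has degree $\sigma_p(u)$, and differs from $\gamma_p(\eta)$ by a power of $\lambda$.
For $\theta\neq0$, no wall contains both $\theta\xi$ and $\eta$.
By Lemma~\ref{lem:local} and Corollary~\ref{cor:all}, the free module $B:=U^{-1}\gr_\eta$ is therefore standard along every line except $\lambda=0$.
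Along that line it agrees with $U^{-1}\ini_uH$.
In particular $B$ is a graded submodule of $S^P$.
By \eqref{eq:period} and (F2),
\begin{equation}\label{eq:B}
B|_{z=0}=\rho(u)\prod_{w(u)>0}\bar w^{-1}\cdot\ini_uH .
\end{equation}

Let $\delta_1\le\dots\le\delta_\chi$ be the degrees of a basis of $\ini_uH$.
By \eqref{eq:B}, $B$ is spanned by the columns of a matrix whose $j$-th column has degree $\delta_j$.
Along $\lambda=0$, it has the same elementary divisors $\lambda^{\delta_j}$ as $\ini_uH$.
So all entries are divisible by $\lambda^{\delta_1}$, and the first column is $\lambda^{\delta_1}$ times a constant vector.
After a constant change of coordinates, column operations clear the rest of the first row.
By induction, $B$ has a basis that does not involve $z$.
Thus $B$ is spanned by the right side of \eqref{eq:B}.
Since $\gr_u$ and $\gr_\eta=UB$ agree along $\lambda=0$, the lemma follows.
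\end{proof}

\section{Interpolation}\label{sec:interp}

Choose $v_1,\dots,v_r$ such that $\xi,v_1/2,\dots,v_r/2$ is a basis of $\Lambda$, and let $\Lambda_+:=\sum_j\ZZ_{\ge0}v_j$.
We write points of $\ft$ as $x=\lambda\xi-v$, with $v$ in the span of the $v_j$.
If the torus acted, (GW4) would identify $\val_v$ with the $q$-adic valuation of its theory on the line $\CC\xi-v$.
We reverse this and interpolate between these lines.

\subsection{Lifting the units}

We now allow $\tau\ne0$, and work with finite sums of homogeneous elements of $H[z,q^{\pm1}][[\tau]]$.
For $v\in\Lambda$, let $\cF_v$ consist of those $f$ for which no $q^{\sigma_p(v)}M_p(f)$ contains a negative power of $q$.
One may use $\mu_p$ in place of $M_p$ here.
By (GW1), $\cF_v$ is stable under $\nabla_a$ and $\nabla_q$.

\begin{lemma}\label{lem:lift}
The module $\cF_v$ is free over $S[q][[\tau]]$, with a basis whose leading vectors at $\tau=0$ form a basis of $\gr_v$.
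An element that satisfies the condition on the $\mu_p$ modulo $z^m$ is congruent modulo $z^m$ to an element of $\cF_v$.
\end{lemma}

\begin{proof}
We lift a basis at $\tau=0$, one order in $\tau$ at a time.
Suppose that $f$ satisfies the condition below order $m$, while some coefficient of order $m$ of $M(f)$ violates it.
Let $\ell$ be the leading vector of that coefficient.

By (GW1), the coefficient lies in the span of $M(H)|_{\tau=0}$ over $S[z^{-1},q^{\pm1}]$.
So $\ell$ lies in the localisation of $\gr_v$ along every line $\theta$.
It is also the leading vector of the same coefficient of $\mu(f)$, so it is regular along $z=0$.
As $\gr_v$ is free, $\ell\in\gr_v$, and we remove it by changing one coefficient of $f$.
Finitely many such steps give the condition in order $m$.

For the lifted basis, the matrix $q^{\sigma(v)}\mu$ is invertible over $\CC[\lambda^{\pm1}][[z,q,\tau]]$.
So the condition says that the coordinates of $f$ contain no negative power of $q$, and likewise modulo $z^m$.
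\end{proof}

A power series in $z$ that depends on $v\in\Lambda_+$ is \emph{balanced} if its coefficient of $z^m$ is a polynomial in $v$ of degree at most $m$, for every $m$.

\begin{proposition}\label{prop:balanced}
There are degree-zero elements $\hat y_v\in\cF_v$ for $v\in\Lambda_+$, with $\hat y_0=1$ and $\hat y_v\equiv y_v$ modulo $(z,\tau)$, such that:
\begin{enumerate}
\item the $\nabla_a\hat y_v$ form a basis of $\cF_v$;
\item the series $J_{p,a}:=z\partial_a\log M_p(\hat y_v)$ are balanced;
\item each coefficient of $z^m$ in $\log\big(q^{\sigma_p(v)}M_p(\hat y_v)/(\rho_p(v)\gamma_p(v)M_p(1))\big)$ is a polynomial in $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) holds for any lift of $y_v$ by Nakayama's lemma, since $\nabla_a\hat y_v\equiv\phi_a\star y_v$.

By induction on $j$, we construct $\hat y_{v+v_j}$ from $\hat y_v$ for $v\in\ZZ_{\ge0}v_1+\dots+\ZZ_{\ge0}v_j$.
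We seek $f=\sum_af^a\phi_a=\sum_mz^mf_m$ of degree zero and put $\hat y_{v+v_j}:=\sum_af^a\nabla_a\hat y_v$.
Then
\begin{equation}\label{eq:step}
M_p(\hat y_{v+v_j})=M_p(\hat y_v)\,(Jf)_p,\qquad (Jf)_p:=\sum_aJ_{p,a}f^a .
\end{equation}
We need $q^{\sigma(v_j)}Jf$ to contain no negative power of $q$.
Write $J=\sum_lz^lJ^{(l)}$, so that $J^{(0)}=\ev$ by (GW5).
For $f_0$ take a fixed lift of $y_{v_j}$ to $\cF_{v_j}$, reduced modulo $z$.
The condition in order $z^m$ is
\[
q^{\sigma(v_j)}\ev(f_m)\equiv-q^{\sigma(v_j)}\sum_{l=1}^mJ^{(l)}f_{m-l}
\]
modulo non-negative powers of $q$.
It is solvable by Lemma~\ref{lem:lift} and (1).
The left side is a linear map of $f_m$ that does not depend on $v$.
We solve using a fixed linear right inverse on its image.

The coordinates of the resulting element in a basis of $\cF_{v+v_j}$ are homogeneous and contain no negative power of $q$.
So they are polynomial in $z$ in each order in $\tau$, and $\hat y_{v+v_j}\in\cF_{v+v_j}$.

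Suppose $J$ is balanced up to order $z^m$.
Then so is $f$, by linearity.
By \eqref{eq:step},
\[
J_{p,a}(v+v_j)-J_{p,a}(v)=z\partial_a\log(Jf)_p ,
\]
and the coefficient of $z^{m+1}$ on the right has degree at most $m$ in $v$.
Summing over the steps, we see that $J$ is balanced up to order $z^{m+1}$.
This proves (2).
Part (3) follows by summing $\log(Jf)_p$ over the steps.
Indeed, the coefficients of $\log([y]_k/y^k)$, expanded in $z$, are polynomials in $k$.
\end{proof}

\subsection{The extended solution}

For $v\in\Lambda_+$, define matrices $\sM^{(d)}$ by
\[
\sum_{d\ge0}q^d\,\sM^{(d)}_{p,a}:=\frac{q^{\sigma_p(v)}M_p(\nabla_a\hat y_v)}{\rho_p(v)\gamma_p(v)}\bigg|_{\tau=0}.
\]
The columns of $\sM^{(0)}$ form a basis of $L_v:=\rho(v)^{-1}\gamma(v)^{-1}\gr_v$.

\begin{proposition}\label{prop:rational}
At $z=1$, each $\sM^{(d)}$ is a rational function of $x=\lambda\xi-v$.
Its poles lie on walls, and their order is bounded in terms of $\bW$.

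The $\CC[\ft]$-module $\cH$ spanned by the columns of $\sM^{(0)}$ is free and graded, and restricts to $H$ on $\CC\xi$.
It is standard away from the linear walls.
Along a linear wall $\alpha^\perp$ it agrees with
\begin{equation}\label{eq:wall}
\Bigg(\prod_{w\in W_p,\ w(u)>0}\frac{w(x)}{\bar w\varepsilon}\Bigg)_p\cdot\ini_uH,
\end{equation}
where $\varepsilon=\alpha(x)/\bar\alpha$ is substituted for $\lambda$, and $u$ is a suitable point of $\alpha^\perp$ on no other linear wall.
\end{proposition}

\begin{proof}
Keep $z$ for the moment and put $x=\lambda\xi-zv$.
By Proposition~\ref{prop:balanced}, the Laurent coefficients of $\sM^{(d)}$ in $z$ are polynomials in $v$.
So it suffices to find a denominator that works for all $v$.
The numerator is then a homogeneous polynomial in $(\lambda,z)$ of fixed degree, with coefficients polynomial in $v$.

By Lemma~\ref{lem:local} and Corollary~\ref{cor:all}, $L_v$ is standard along the line $\theta$ unless $\theta\xi-v$ lies on a linear wall.
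In that case its poles have order at most $n$.
Hence $\prod_{\beta\in\cB}\beta(x)^n$ is a denominator for $\sM^{(0)}$.

Let $\sum_jq^jA_j$ be the matrix of $\nabla_q$ in the basis $\nabla_a\hat y_v$ at $\tau=0$.
The $A_j$ have entries in $S$.
By (GW1), the $p$-th rows satisfy
\[
\sM^{(d)}_p\big(\sigma_p(x)+dz-A_0\big)=\sum_{j\ge1}\sM^{(d-j)}_pA_j .
\]
The case $d=0$ shows that $A_0$ has eigenvalues $\sigma_{p'}(x)$.
So step $d$ multiplies the denominator by $\prod_{p'}(\sigma_p(x)-\sigma_{p'}(x)+dz)$.
Each wall occurs at most $\chi$ times in this way, which proves the first paragraph.

At $v=0$, the columns of $\sM^{(0)}$ are the $\phi_a$.
On every line parallel to $\xi$, the leading coefficient of $\det\sM^{(0)}$ in $\lambda$ is the same non-zero constant.
So every component of its zero divisor meets the general such line.
On the Zariski dense set of lines with $v\in\Lambda_+$, all zeros lie on linear walls.
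Hence $\cH$ is standard away from these walls.

Now let $v=u+m\xi\in\Lambda_+$, with $m\in\ZZ$ and with $u\in\alpha^\perp$ on no other linear wall.
We have $\rho(v)=\rho(u)$, and $\gamma(v)/\gamma(m\xi)$ is $\gamma(u)$ with $\lambda-mz$ in place of $\lambda$.
By Lemmas~\ref{lem:local} and~\ref{lem:wall}, $\cH$ and \eqref{eq:wall} therefore have the same restriction to the line $\CC\xi-v$ near the point $-u$.
Within a suitable component of the complement of the other linear walls in $\alpha^\perp$, these $u$ are Zariski dense, and \eqref{eq:wall} does not depend on $u$.
So the transition matrix between the two modules has no pole along $\alpha^\perp$, and neither has its inverse.

Finally, the free module $\cH$ is the intersection of its localisations in codimension one.
As \eqref{eq:wall} is spanned by homogeneous vectors, $\cH$ is graded.
\end{proof}

Choose a homogeneous basis $h_a$ of $\cH$ that restricts to $\phi_a$ on $\CC\xi$.

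\begin{proposition}\label{prop:algebra}
The module $\cA:=h_0^{-1}\cH$ is a graded subalgebra of $\CC[\ft]^P$.
\end{proposition}

\begin{proof}
For $v\in\Lambda_+$, the vectors $h_a(\lambda\xi-zv)$ form a basis of $L_v$.
Indeed, they span it at $z=1$, and they are independent at $z=0$.
The class of $\hat y_v$ in $L_v$ has degree zero, so it is a multiple of $h_0(\lambda\xi-zv)$.
Let $J_a:=(J_{p,a})_p$.
Since $\nabla_a\hat y_v$ and $\nabla_a\nabla_b\hat y_v$ lie in $\cF_v$, at $q=\tau=0$ we have
\[
h_0J_a=\sum_bg_{ab}h_b,\qquad J_aJ_b+z\partial_aJ_b=\sum_cC_{ab}^cJ_c ,
\]
with $g_{ab},C_{ab}^c\in S$ homogeneous.
The $J_a$ and the $h_a(\lambda\xi-zv)$ are balanced and independent at $z=0$.
So $g$ and $C$ are balanced too.

The \emph{top part} of a balanced series keeps the terms of degree exactly $m$ in $v$ in its coefficient of $z^m$.
It is a formal function of $x=\lambda\xi-zv$.
Taking top parts is multiplicative, fixes the $h_a$, and kills $z\partial_aJ_b$.
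It turns $g$ and $C$ into polynomials on $\ft$.
So the top parts of the $J_a$ span a module closed under multiplication.
The top part of $g$ is the identity on $\CC\xi$, and its determinant has degree zero, so it is invertible.
Hence this module is $\cA$.
Its entries are integral over $\CC[\ft]$, so they are polynomials.
\end{proof}

\section{The central charge}\label{sec:charge}

It remains to find the Chern classes in $\cA$.
The character $\rho_p$ is positive on $\Lambda_+\subset2\Lambda$.
So there is a real linear form $\ell_p$ with $e^{\ell_p(\lambda\xi-v)}=\rho_p(v)$ for $v\in\Lambda_+$.
Fix an index $a$ and a real number $t$.
For $x_0\in\ft$ and $c\in\RR$, define meromorphic functions on $\ft\otimes\CC$ by
\[
Z_{p,d}:=(-e^t)^d\,e^{\ell_p+t\sigma_p}\,\sM^{(d)}_{p,a}\prod_{w\in W_p}\Gamma(-w),
\qquad
Z[x_0,c]:=\sum_{\sigma_p(x_0)+d=c}Z_{p,d}.
\]
All their poles lie on walls.

\begin{lemma}\label{lem:line}
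Let $x_0=\theta\xi-v$ with $v\in\Lambda_+$.
Then the restriction of $Z[x_0,c]$ to the line $\CC\xi-v$ is regular at $x_0$.
\end{lemma}

\begin{proof}
We may assume $\theta\in\QQ$.
Put $\varphi_w:=\lceil\theta\bar w\rceil-\theta\bar w$.
By Proposition~\ref{prop:poles},
\[
M(\nabla_a\hat y_v)|_{\tau=0}=q^{-k(\theta\xi)}\gamma(\theta\xi)\sum_jq^jb_j
\qquad\text{with }b_j\in H^\theta\otimes\cO_\theta .
\]
The term of $Z[x_0,c]$ at $p$ involves only $j=c+\age_p(\theta\xi)$, which is constant on each component $Y$ of $X^\theta$.
By the reflection formula for $\Gamma$, the contribution of $Y$ is a constant multiple of
\[
\sum_{p\in P\cap Y}\frac{(b_j)_p\;e^{(t-\pi\ii)\bar\sigma_p\varepsilon}}
{\prod_{w\in W_p}\Gamma(1-\varphi_w+\bar w\varepsilon)\,\big(1-e^{2\pi\ii(\varphi_w-\bar w\varepsilon)}\big)} .
\]
By localisation, this is the integral over $Y$ of $b_j$ times a characteristic class of the eigenbundles of $TX|_Y$.
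So it is regular at $\varepsilon=0$.
\end{proof}

If a weight is small compared with the others, these lines may meet its walls only in lattice points.
So the next result does not follow from Lemma~\ref{lem:line} by density alone.

\begin{theorem}\label{thm:charge}
For all $x_0\in\ft$ and $c\in\RR$, the function $Z[x_0,c]$ is holomorphic at $x_0$.
\end{theorem}

\begin{proof}
For a wall $D$ and an affine function $g$ on $D$, let $Z_g$ be the sum of the $Z_{p,d}$ with $(\sigma_p+d)|_D=g$.
Call $D$ \emph{polar} if some $Z_g$ has a pole along $D$.
For $x\in D$ we have $Z[x,c]=\sum_{g(x)=c}Z_g$.
Hence, near $x$, the function $Z[x,c]$ has poles only along polar walls.

Assume for contradiction that polar walls exist.
Choose one, $D=\{\alpha=\kappa\}$, whose direction is maximal for $\preceq$.
Let $k\ge1$ be the largest pole order of any $Z_g$ along $D$, and put $F_g:=((\alpha-\kappa)^kZ_g)|_D$.
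Choose an open convex cone $\fc\subset\alpha^\perp$, contained in $\RR\xi-\sum_j\RR_{>0}v_j$, that meets no other linear wall.
Among the $g$ with $F_g\ne0$, take those whose linear part is smallest on $\fc$.
Take the smallest $g$ of these, and write $F:=F_g$.

For $x_0\in D$, the \emph{deep translates} of $x_0$ are the points $x_0+su$, where $u\in\fc\cap2\Lambda$ and the integer $s$ is large in terms of $x_0$ and $u$.
At a deep translate $x$, no other $g'$ with $F_{g'}\neq0$ takes the value $g(x)$.
Therefore
\begin{equation}\label{eq:F}
F=\big((\alpha-\kappa)^kZ[x,g(x)]\big)\big|_D .
\end{equation}

For each weight that is positive on $\fc$, substitute $\Gamma(-w)=-\pi/(\Gamma(1+w)\sin\pi w)$.
Expanding in a fixed direction transverse to $D$, we obtain a finite sum
\[
F=\sum_jG_jT_j ,
\]
with linearly independent $G_j$, of the following kind.
\begin{itemize}
\item Each $G_j$ is a polynomial in rational functions with poles on walls, real exponentials, and the functions $\Gamma^{\pm1}$ and $(\log\Gamma)^{(m)}$ evaluated at real affine functions that increase along $\fc$.
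\item Each $T_j$ lies in the span $\mathcal T$ of the transverse derivatives of bounded order of the functions $\prod_{w\in I}(\sin\pi w)^{-1}$, where $I\subset W_p\setminus\QQ\alpha$.
\end{itemize}
The $G_j$ are regular at deep translates, and the $T_j$ are periodic under $2\Lambda\cap\alpha^\perp$.
The space $\mathcal T$ is finite-dimensional and does not depend on $i$.

\textit{Claim 1: If $\sum_jc_jG_j$ vanishes at the deep translates of one point $x_0$, then all the constants $c_j$ are zero.}

\textit{Proof of Claim 1:}
The exponential function and $\Gamma|_{(0,\infty)}$ are definable in one o-minimal structure \cite{DS}.
So on each ray $x_0+\RR_{>0}u$, the sum vanishes at all sufficiently distant points.
These rays are dense in $x_0+\fc$.
Hence the sum vanishes identically, which proves Claim 1.

\textit{Claim 2: No $T_j$ has a pole along $E=D\cap D'$, where $D'$ is a wall with direction $\beta\not\preceq\alpha$.}

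\textit{Proof of Claim 2:}
A wall other than $D$ that contains a translate of $E$ inside $D$ also has direction $\not\preceq\alpha$.
So it is not polar.
By \eqref{eq:F}, $F$ is therefore regular at the deep translates of a general point $x_0\in E$.
Suppose that the largest pole order of the $T_j$ along $E$ is positive, and let $c_j$ be their coefficients of that order at $x_0$.
By periodicity, $\sum_jc_jG_j$ vanishes at the deep translates of $x_0$.
This contradicts Claim 1 and proves Claim 2.

\textit{Claim 3: Each $T_j$ is invariant under $\ft_\alpha$.}

\textit{Proof of Claim 3:}
Let $\zeta\in\ft_\alpha\cap\Lambda$, and let $x_0\in D$ be general.
The line $x_0+\CC\zeta$ crosses only walls of the kind in Claim 2.
So $s\mapsto T_j(x_0+s\zeta)$ is entire.
It is periodic, and it is bounded as $\operatorname{Im}s\to\pm\infty$ by the definition of $\mathcal T$.
Thus it is constant, which proves Claim 3.

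\textit{Conclusion:}
Let $D^\circ$ be the complement in $D$ of the other walls with direction $\preceq\alpha$.
The $T_j$ are regular on $D^\circ$.
Let $x$ be a deep translate of a point $x_0\in D^\circ\cap(\RR\xi+2\Lambda)$.
Then $D$ is the only polar wall through $x$, so $(\alpha-\kappa)^kZ[x,g(x)]$ is holomorphic at $x$.
Moreover $x\in\RR\xi-\Lambda_+$ by the choice of $\fc$.
So this function vanishes at $x$ by Lemma~\ref{lem:line}.
By \eqref{eq:F} and Claim 1, all $T_j(x_0)$ are zero.
By Claim 3, the $T_j$ vanish on
\begin{equation}\label{eq:set}
D^\circ\cap(\RR\xi+2\Lambda+\ft_\alpha).
\end{equation}

The elements of $\mathcal T$ that are regular on $D^\circ$ are determined by their values on some finite set, and hence on every nearby finite set.
By Lemma~\ref{lem:dense}(3), the set \eqref{eq:set} contains such a finite set for large $i$.
This is uniform in $D$, since there are finitely many walls modulo $2\Lambda$.
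So all $T_j$ vanish and $F=0$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{The cohomology of the hidden torus}

For a $\CC[\ft]$-module $L$ of vectors, let $L^\vee$ be its dual with respect to $\langle f,g\rangle:=\sum_pf_pg_p/e_p$.

\begin{theorem}\label{thm:ring}
The module $\cH$ is a graded subalgebra of $\CC[\ft]^P$ with $\cH^\vee=\cH$.
It contains $(f(W_p))_p$ for every symmetric polynomial $f$.
The weight system $\bW$ is admissible.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:charge} with $x_0=0$ and $c=0$, and put
\[
\Theta_p:=e^{\ell_p+t\sigma_p}\prod_{w\in W_p}\Gamma(1-w).
\]
It follows that $\langle\Theta,h\rangle$ is holomorphic at $0$ for all $h\in\cH$.
As $\cH$ is graded, every homogeneous component of $\Theta$ lies in $\cH^\vee$.

In particular $1\in\cH^\vee$.
Since $\cH$ is an $\cA$-module by Proposition~\ref{prop:algebra}, we get $\cA\subset\cH^\vee$.
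The determinant of the pairing between $\cA$ and $\cH$ is a non-zero polynomial of degree $2\sum d_a-n\chi=0$.
So $\cA=\cH^\vee$.
As $\cA$ is an algebra, it also contains the homogeneous components of
\[
\log\Theta_p=\ell_p+(t-\Gamma'(1))\sigma_p+\sum_{k\ge2}\frac{\zeta(k)}k\sum_{w\in W_p}w^k .
\]
Varying $t$, we see that $\cA$ contains all power sums of the weights, and hence all symmetric polynomials.

\textit{Claim 1: $h_0=1$, so that $\cH=\cA$.}

\textit{Proof of Claim 1:}
We have $\cH=h_0\cH^\vee$.
Away from the linear walls both modules are standard, so the entries of $h_0$ are units there.
Let $L$ be the localisation of $\cH$ along a linear wall $\alpha^\perp$.
Let $m_p^\pm$ be the number of $w\in W_p\cap\QQ\alpha$ with $\pm\bar w>0$.
By \eqref{eq:wall}, and by \eqref{eq:D} for $\theta=0$ and $\eta=u\pm s\xi$ with $s>0$ small, the module $\ini_{\pm\xi}L$ is diagonal with entries $\alpha^{m_p^\pm}$.
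The order of $e_p$ along $\alpha^\perp$ is $m_p^++m_p^-$.
Therefore
\[
\ini_\xi(L^\vee)=(\ini_{-\xi}L)^\vee=\ini_\xi L .
\]
So the entries of $h_0$ have no zeros or poles at all.
They equal $1$ on $\CC\xi$, which proves Claim 1.

It follows that $\sum_pf(W_p)/e_p$ is a polynomial for every symmetric $f$.

\textit{Claim 2: The span $V_p$ of $W_p$ does not depend on $p$, and so equals $\ft^\vee$.}

\textit{Proof of Claim 2:}
The degree-zero part of $\cA$ is $\CC$.
So it suffices to show that the indicator function of each set $\{p:V_p=V\}$ lies in $\cA$.
We may check this in the completed localisation along each linear wall $\alpha^\perp$.
By Hensel's lemma, this algebra splits according to the multiset $W_p$ modulo $\alpha$.
If the multiset contains $0$, then $\alpha\in V_p$, and the multiset determines $V_p$.
Otherwise $e_p$ is a unit.
The vector with the single entry $e_p$ at $p$ lies in $\cA^\vee=\cA$, so the indicator of $p$ lies in the localisation.
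This proves Claim 2 and the theorem.
\end{proof}

\subsection{Finiteness}

\begin{theorem}\label{thm:families}
For each $n$ and $\chi$, there are finitely many admissible weight systems such that every monotone space of type $(n,\chi)$ is a projection of one of them.
\end{theorem}

\begin{proof}
There are countably many admissible systems $\bW_1,\bW_2,\dots$ of type $(n,\chi)$.
Suppose that no finite set of them accounts for all circle spaces.
Choose a circle space $X_i$ that is a projection of none of $\bW_1,\dots,\bW_i$.
By \S\ref{sec:seq} and Theorem~\ref{thm:ring}, infinitely many $X_i$ are projections of a single admissible system.
This is a contradiction.

Now let a torus $T$ act on a monotone space.
Each primitive cocharacter on which no weight vanishes gives a circle space of the same type.
Its weights satisfy the linear relations of one of our finitely many systems, for one of finitely many labellings.
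Each such choice cuts out a linear subspace of $\operatorname{Lie}(T)$.
Finitely many proper subspaces cannot contain all these cocharacters.
So for some choice the relations hold for the weights of $T$, which gives the required homomorphism.
\end{proof}

\begin{corollary}\label{cor:cob}
For each $n$ and $\chi$, the monotone spaces of type $(n,\chi)$ fall into finitely many complex cobordism classes.
\end{corollary}

\begin{proof}
Let $\bW$ be admissible, and let $f$ be a homogeneous symmetric polynomial of degree $n$.
Then $\sum_pf(W_p)/e_p$ is a polynomial of degree zero.
By localisation \cite{AB}, this constant is the corresponding Chern number of every projection of $\bW$.
By the theorem of Milnor and Novikov, the Chern numbers determine the complex cobordism class.
\end{proof}

\subsection{Moment polytopes}\label{sec:polytopes}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Let $X$ be a projection of one of the systems $\bW$ of Theorem~\ref{thm:families}.
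By monotonicity and the convexity theorem, its moment polytope is a translate of the image of the convex hull of the $-\sigma_p$.
Each $W_p$ spans $\ft^\vee$.
So $\dim\ft\le n$, and every weight of $\bW$ is a rational combination of $W_p$.
These finitely many relations are preserved by projection.
\end{proof}

\end{document}
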